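\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\area{\operatorname{area}}
\def\card{\operatorname{card}}
\def\meas{\operatorname{meas}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\inn#1#2{\langle#1,#2\rangle}
\def\lc{\lesssim}
\def\gc{\gtrsim}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\om{\omega}
\def\Om{\Omega}
\def\bbA{\mathbb{A}}
\def\bbD{\mathbb{D}}
\def\bbR{\mathbb{R}}
\def\bbS{\mathbb{S}}
\def\bbT{\mathbb{T}}
\def\bbZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\kunit{{\tfrac{k}{|k|}}}
\def\pf#1{\medskip\noindent{\bf #1.}}

\begin{document}

\title[The eighth moment of the lattice point discrepancy]
{The eighth moment of the lattice point discrepancy
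for convex domains in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For planar convex domains with curvature bounded below, and no smoothness,
we prove that the bound $O(t^{1/2+\eps})$ for the lattice point discrepancy
holds in the eighth power mean, even after taking the supremum over all
translates. The exponent $8$ is best possible. For an arbitrary convex domain
the same bound holds after almost every rotation.
\end{abstract}

\maketitle

\section{Introduction}

Iosevich, Sawyer and Seeger \cite{ISS2} showed that a lower bound on the
curvature is enough, without any smoothness, for the planar lattice point
discrepancy to have the expected size in mean square. In this paper we
determine how far this phenomenon extends. For their class of domains we
find the sharp growth exponent of every higher power mean, and the sharp bound
for the measure of the set of dilations on which the discrepancy is large.

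Let $\Om\subset\bbR^2$ be a bounded open convex set with $0\in\Om$.
For $t>0$ and $z\in\bbR^2$ put
\begin{equation}\label{defE}
E(t,z)=\card\big(\bbZ^2\cap(t\Om+z)\big)-t^2\area(\Om),
\qquad E^*(t)=\sup_{z}|E(t,z)|.
\end{equation}
The central conjecture, due to Hardy in the case of the disc, is that
$E(t,0)=O(t^{1/2+\eps})$ if the boundary is smooth and positively curved.
For such boundaries van der Corput's exponent $2/3$ was lowered to $131/208$
by Huxley \cite{Hu2}. A construction of Jarn\'\i k \cite{J} shows that
curvature alone does not allow any exponent below $2/3$.

Most of the evidence for the conjecture concerns averages. We write
\begin{equation}\label{defG}
\cG_p(R,z)=\Big(\frac1R\int_R^{2R}|E(t,z)|^pdt\Big)^{1/p},\qquad
\cG^*_p(R)=\Big(\frac1R\int_R^{2R}E^*(t)^pdt\Big)^{1/p}.
\end{equation}
The conjecture is equivalent to the bound $\cG_p(R,0)=O(R^{1/2+\eps})$ for all
finite $p$. For $p=2$ and smooth boundaries Nowak \cite{No} obtained
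$O(R^{1/2})$. Bleher \cite{B} found the asymptotics and a limit distribution,
and shorter intervals were treated in \cite{Hu1}, \cite{ISS1}. For the disc
Heath-Brown \cite{HB} reached $p=28/3$; see also the survey \cite{IKKN}. That
argument uses the fact that the relevant frequencies are square roots of
integers. For general domains higher means have been studied when the center
$z$ is averaged as well, following Kendall \cite{K}; see \cite{Hu3}, \cite{CGG}.

To state the curvature hypothesis let
$\rho^*(\xi)=\sup\{\inn x\xi:x\in\Om\}$, and for $\theta\in S^1$, $\delta>0$ let
\[
\mu(\theta,\delta)=\diam\{x\in\overline\Om:\inn x\theta\ge\rho^*(\theta)-\delta\}.
\]
As in \cite{ISS2} we say that the curvature is bounded below if
\begin{equation}\label{curv}
\mu(\theta,\delta)\le C\delta^{1/2}\quad\text{ for all }\theta\in S^1,\ \delta>0.
\end{equation}
(In \cite{ISS2} the base chord of the cap is used, which leads to the same
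condition.) The boundary may have infinitely many corners.

\begin{thm}\label{thm:main}
Suppose that \eqref{curv} holds. Then for $\eps>0$, $R\ge2$ and $V>0$
\begin{equation}\label{tail}
\meas\{t\in[R,2R]:E^*(t)>V\}\le C_{\eps,\Om}\,R^{5+\eps}V^{-8}.
\end{equation}
Moreover
\begin{equation}\label{moments}
\cG_p^*(R)\le C_{\eps,\Om}
\begin{cases}
R^{\frac12+\eps}&\text{ if }\ 2\le p\le8,\\
R^{\frac23-\frac4{3p}+\eps}&\text{ if }\ 8\le p<\infty.
\end{cases}
\end{equation}
\end{thm}

Note that the supremum over the centers is taken inside the integral.
A large value $V$ of $E^*$ persists, up to a constant factor, on an interval
of length about $V/R$. Thus \eqref{tail} contains, up to $R^\eps$, both the mean
square bound and van der Corput's pointwise bound.

For a fixed center and $p<8$ the loss $R^\eps$ can be removed under a very
weak regularity assumption.

\begin{thm}\label{thm:noloss}
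Suppose that \eqref{curv} holds and that $\partial\Om$ is of class
$C^{1,\alpha}$ for some $\alpha>0$. Then for $p<8$, $R\ge 2$ and all $z$
\begin{equation}\label{noloss}
\cG_p(R,z)\le C_{p,\Om}R^{1/2}.
\end{equation}
If $\partial\Om$ is of class $C^2$ then $t^{-1/2}E(t,z)$ is almost periodic in
the sense of the Besicovitch space $B^p$ for every $p<8$. In particular
the limits
\[\lim_{R\to\infty}\frac1R\int_1^R\big(t^{-1/2}E(t,z)\big)^mdt,\qquad m=1,\dots,7,\]
exist.
\end{thm}

The estimate \eqref{tail} is sharp throughout the range $R^{1/2}<V<R^{2/3}$.
This is so already for one $C^2$ domain and one center.

\begin{thm}\label{thm:sharp}
There is a convex domain with $C^2$ boundary and everywhere positive curvature
with the following property. For every $\sigma\in(1/2,2/3)$ and $\eps>0$ there
are arbitrarily large $R$ for which
\begin{equation}\label{taillower}
\meas\{t\in[R,2R]:|E(t,0)|>R^\sigma\}\ge R^{5-8\sigma-\eps}.
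\end{equation}
Hence, for every $p>8$, $\cG_p(R,0)$ is not $O(R^{\beta})$ for any
$\beta<\frac23-\frac4{3p}$.
\end{thm}

If the curvature hypothesis is dropped then \eqref{tail} may fail, as the square
shows. However the failure is confined to a null set of orientations.

\begin{thm}\label{thm:rot}
Let $\Om$ be any bounded open convex set containing the origin. Then
\eqref{tail} and \eqref{moments} hold for almost every rotation of $\Om$,
with constants depending on the rotation.
\end{thm}

We also obtain a sharp pointwise result along generic arithmetic progressions.
Its exponent $5/8$ is smaller than $131/208$, although no smoothness is assumed.

\begin{thm}\label{thm:ae}
Let $\Om$ satisfy \eqref{curv}, or let it be one of the rotated domains in
Theorem \ref{thm:rot}. Then for almost every $a>0$ and every $\eps>0$
\[
E^*(ma)=O(m^{5/8+\eps}),\qquad m=1,2,\dots.
\]
For the domain of Theorem \ref{thm:sharp} and almost every $a$ the exponent
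$5/8$ cannot be lowered.
\end{thm}

\noindent{\it Remark.}
We make no progress on the pointwise conjecture for smooth domains.
By Theorem \ref{thm:sharp}, any proof of the conjectured mean bound for some
$p>8$ has to use more than two derivatives of the boundary.
We do not know whether \eqref{noloss} holds for $p=8$, or without the
$C^{1,\alpha}$ assumption.

\medskip

{\it Structure of the paper:}
In \S\ref{sec:first} we smooth and decompose the discrepancy, along the lines
of \cite{ISS2}. The resulting pieces are then regarded as functions of the three
variables $(z,t)$. Their spectrum lies near the cone $\tau=\rho^*(\xi)$, which
may be rough and may have flat parts. In \S\ref{sec:cone} we deduce a decoupling
inequality for this cone from a theorem of Roy \cite{Ro} on convex curves;
this theorem is the only deep result that we quote. The use of decoupling to
estimate periodic exponential sums goes back to Bourgain and Demeter \cite{BD};
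for cones see also \cite{BW}.

The main estimate is a sixth power bound, proved in \S\ref{sec:six}. A flat
sector of the cone may contain many lattice points, but their Fourier
coefficients are correspondingly small. In \S\ref{sec:proofs} we pass from the
exponent $6$ to $8$ by noting that a discrepancy of size $V$ can only come from
frequencies between $V^2/R$ and $R/V$. Theorem \ref{thm:noloss} is proved in
\S\ref{sec:noloss}, and the example is constructed in \S\ref{sec:sharp}.

\section{Smoothing and dyadic decompositions}\label{sec:first}

In this section $\Om$ is an arbitrary convex domain with
$B(0,r_1)\subset\Om\subset B(0,r_2)$, where $r_1\le1$. We may and shall assume
that $R$ is large. We write $e(s)=e^{2\pi is}$.\footnote{The constants in
$\lc$, $\gc$, $\approx$ and $O(\cdot)$ may depend on $r_1$, $r_2$, $\eps$
and $p$. When a curvature or regularity hypothesis is in force they may also
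depend on the constants in it. The value of $\eps$ may change from line to line.}
Shrinking a cap towards a point of contact of its supporting line shows that
\begin{equation}\label{doubling}
\mu(\theta,\delta)\le\mu(\theta,A\delta)\le A\mu(\theta,\delta),\qquad A\ge1.
\end{equation}

Fix a smooth even $\zeta\ge0$, supported in $B(0,r_1)$ and with integral $1$.
For $0<\eta\le1$ let $E_\eta(t,\cdot)$ be the convolution of $E(t,\cdot)$ with
$\eta^{-2}\zeta(\cdot/\eta)$. Since $t\Om+B(0,\eta r_1)\subset(t+\eta)\Om$ we have,
for $R\le t\le2R$,
\begin{equation}\label{sandwich}
E_\eta(t-\eta,z)-CR\eta\le E(t,z)\le E_\eta(t+\eta,z)+CR\eta .
\end{equation}
Poisson summation gives
\begin{equation}\label{poisson}
E_\eta(t,z)=\sum_{k\ne0}\widehat\zeta(\eta k)c_k(t)e(\inn kz),
\qquad c_k(t)=t^2\int_\Om e(t\inn ky)\,dy.
\end{equation}

Let $J$ run through $1,2,4,\dots$, and put
\begin{align*}
\bbD_J&=\{k\in\bbZ^2:J\le\max(|k_1|,|k_2|)<2J\},\\
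\cH_J&=\{h=2^{-n}R:\ n=0,1,\dots,\ \ h\ge4/(r_1J)\}.
\end{align*}
For $k\in\bbD_J$ and $h\in\cH_J$ define
\begin{equation}\label{defa}
a_{k,h}=\frac hJ\,\mu\big(\kunit,\tfrac1{hJ}\big).
\end{equation}

\begin{lem}\label{lem:dec}
For $k\in\bbD_J$ there is a decomposition
\[
c_k=\sum_{h\in\cH_J}\big(b_{k,h}+\overline{b_{-k,h}}\big)+d_k
\]
in which the Fourier transform of $b_{k,h}$ is supported in
$[\rho^*(k)-2/h,\rho^*(k)]$ and, for all real $t$,
\[
|b_{k,h}(t)|\lc(1+|t|/R)^2a_{k,h},\qquad |d_k(t)|\lc J^{-2}.
\]
\end{lem}

\pf{Proof}
Let $L_k(s)$ be the length of the chord $\{y\in\Om:\inn ky=\rho^*(k)-s\}$.
This function is concave on $(0,\rho^*(k)+\rho^*(-k))$, it vanishes elsewhere, and
\[
c_k(t)=t^2|k|^{-1}e(t\rho^*(k))\int L_k(s)e(-ts)\,ds.
\]
Let $\beta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
Put $\beta_R(s)=\beta(Rs)$, and $\beta_h(s)=\beta(hs)-\beta(2hs)$ for $h<R$.
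We define $b_{k,h}$ by inserting $\beta_h(s)$ in the last integral.
The statement on the Fourier support is then clear.

Write $\mu_k=\mu(k/|k|,1/(hJ))$. Since $4/h\le r_1J\le\rho^*(k)$, the function
$L_k$ is concave on $(0,4/h)$, and by \eqref{doubling} it lies between $0$ and
$4\mu_k$ there. For $h=R$ the bound for $b_{k,h}$ follows by taking absolute
values. For $h<R$ the derivative $L_k'$ is monotone and $O(h\mu_k)$ on
$[1/(2h),2/h]$, which contains the support of $\beta_h$. Hence $(\beta_hL_k)''$ is
a measure of total variation $O(h\mu_k)$, and we integrate by parts twice.

The terms $\overline{b_{-k,h}}$ are the corresponding pieces at the other end of
the support of $L_k$. The cutoff which remains vanishes within distance $r_1J/8$
of both ends. On its support $L_k=O(1)$ and $L_k'=O(1/J)$, so two
integrations by parts give the bound for $d_k$.\qed

\medskip

Now set
\begin{equation}\label{defF}
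F_{J,h}(t,z)=\sum_{k\in\bbD_J}\widehat\zeta(\eta k)b_{k,h}(t)e(\inn kz),
\qquad\om_J=(1+\eta J)^{-1},
\end{equation}
and note that $|\widehat\zeta(\eta k)|\lc\om_J$ on $\bbD_J$.
If $\eta\ge R^{-3/5}$ the terms with $J>R$ are negligible, by the rapid decay of
$\widehat\zeta$. Thus for $R/2\le t\le3R$
\begin{equation}\label{pieces}
E_\eta(t,z)=2\operatorname{Re}\sum_{J\le R}\sum_{h\in\cH_J}F_{J,h}(t,z)+O(\log R).
\end{equation}
The number of terms is $O(\log^2R)$.

The shape of $\Om$ will enter through a single quantity. Let $g(k)$ be the
greatest common divisor of $k_1$ and $k_2$, and let
\begin{equation}\label{defA}
\cA=\cA_\Om(R)=1+\max_{J\le R}\,\max_{h\in\cH_J}\,
\frac Jh\sum_{k\in\bbD_J}g(k)^{2/3}a_{k,h}^2.
\end{equation}
By the Cauchy--Schwarz inequality
\begin{equation}\label{trivial}
|F_{J,h}(t,z)|\lc\om_J(\cA hJ)^{1/2},\qquad |t|\le3R.
\end{equation}
Observe that
\begin{equation}\label{gcd}
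\sum_{k\in\bbD_J}g(k)^{2/3}\lc\sum_{m<2J}m^{2/3}(J/m)^2\lc J^2.
\end{equation}
If \eqref{curv} holds then $a_{k,h}\lc h^{1/2}J^{-3/2}$, and so $\cA\lc1$.

\section{Decoupling for the cone over a convex curve}\label{sec:cone}

Let $\ga$ be a convex function. We call an interval with endpoints $s_0<s_1$
{\it $\Delta$-flat} if
\[(s_1-s_0)\big(\ga'_-(s_1)-\ga'_+(s_0)\big)\le\Delta,\]
where $\ga'_\pm$ are the one-sided derivatives. The following extension of the
planar theorem of \cite{BD} is the main result of Roy \cite{Ro}. Its proof
builds on the method of \cite{GMW}.

\begin{thm}[\cite{Ro}]\label{thm:roy}
Let $\ga$ be convex on $[0,1]$ with $0\le\ga'\le1$, and let $0<\delta\le1$,
$\eps>0$. There is a partition of $[0,1]$ into at most
$C_\eps\delta^{-1/2-\eps}$ intervals $U$, each $2\delta$-flat and of length at least
$\delta$, such that
\[
\|f\|_{L^6(\bbR^2)}\le C_\eps\delta^{-\eps}\Big(\sum_U\|P_Uf\|_{L^6(\bbR^2)}^2\Big)^{1/2}
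\]
whenever $\widehat f\in L^2$ is supported in
$\{(x,y):0\le x\le1,\ |y-\ga(x)|\le\delta\}$. Here $P_U$ is the Fourier projection
to the strip $x\in U$, and $C_\eps$ does not depend on $\ga$.
\end{thm}

In \cite{Ro} this is stated for Schwartz functions, and the $L^2$ case follows by
density. The number of intervals is bounded there by $C_\eps\delta^{-\eps}$ times
the number of $\delta$-caps needed to cover the curve. That number is always
$O(\delta^{-1/2})$, see \cite{SZ}.

From now on $\ga(s)=\rho^*(s,1)$. This function is convex and $|\ga'|\le r_2$.
For $f\in L^2(\bbR^3)$, with frequency variables $(\xi_1,\xi_2,\tau)$, let $f_I$ be
the Fourier projection to the sector $\xi_1/\xi_2\in I$.

\begin{prop}\label{prop:cone}
Let $0<\delta\le1$ and $\eps>0$. There is a partition of $[-2,2)$ into
$O(\delta^{-1/2-\eps})$ intervals $I=[s_0,s_1)$, each $O(\delta)$-flat, such that
\begin{equation}\label{conedec}
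\|f\|_6\lc\delta^{-\eps}\Big(\sum_I\|f_I\|_6^2\Big)^{1/2}
\end{equation}
whenever $\widehat f\in L^2(\bbR^3)$ is supported in
\[
\{(\xi,\tau):1/2\le\xi_2\le3,\ |\xi_1|\le2\xi_2,\ |\tau-\rho^*(\xi)|\le4\delta\}.
\]
\end{prop}

\pf{Proof}
We use the iteration of Pramanik and Seeger \cite{PS}. Let
$m=\lceil1/\eps\rceil$ and $\kappa=\delta^{1/m}$. We may assume $\kappa\le1/10$,
since otherwise a single interval will do. Cut the range of $\xi_2$ into
$O(1/\kappa)$ slabs $(1-\kappa)a\le\xi_2\le a$ with $a\ge1/2$. Fourier projections to
slabs are uniformly bounded on $L^6$. So, at the cost of a factor
$\kappa^{-1}\le\delta^{-\eps}$, we may assume that $\widehat f$ lives in one slab.
The partition will not depend on the slab.

Put $\Delta_j=8(1+r_2)(6\kappa)^j$; the interval $[-2,2)$ is $\Delta_0$-flat.
Suppose that $j<m$ and that $I=[s_0,s_0+\ell)$ is $\Delta_j$-flat. The function
\[
\widetilde\ga(u)=\Delta_j^{-1}\big(\ga(s_0+\ell u)-\ga(s_0)-\ell u\,\ga_+'(s_0)\big),
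\qquad 0\le u\le1,
\]
is convex, with $0\le\widetilde\ga\le1$ and $0\le\widetilde\ga'\le1$.
Introduce the linear coordinates
\[
v=\frac{\xi_2}a,\qquad x=\frac{\xi_1-s_0\xi_2}{a\ell},\qquad
y=\frac{\tau-\ga(s_0)\xi_2-\ga'_+(s_0)(\xi_1-s_0\xi_2)}{a\Delta_j},
\]
and write $\xi_1/\xi_2=s_0+\ell u$, so that $x=uv$. On the support of
$\widehat{f_I}$ we have $1-\kappa\le v\le1$ and
$|y-v\widetilde\ga(u)|\le8\delta/\Delta_j\le\kappa$. Hence
\[
0\le u-x\le\kappa,\qquad|y-\widetilde\ga(x)|\le3\kappa.
\]
Freeze the variable dual to $v$, apply Theorem \ref{thm:roy} with $3\kappa$ in
place of $\delta$, and use Minkowski's inequality. This decouples $f_I$ into strips
$x\in U$. As the intervals $U$ have length at least $3\kappa$, each strip meets at
most two adjacent sectors $u\in U$. Since $P_U$ is bounded on $L^6$ we may
therefore replace the strips by the sectors.

Thus $I$ has been split into $O(\kappa^{-1/2-\eps})$ intervals which are
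$\Delta_{j+1}$-flat, with a decoupling constant $O(\kappa^{-\eps})$.
After $m$ such steps we obtain the assertion, with $2\eps$ in place of $\eps$.\qed

\medskip

We need a periodic version. Let
\begin{equation}\label{periodic}
f(t,z)=\sum_{|k_1|\le k_2,\ J\le k_2<2J}f_k(t)e(\inn kz),
\end{equation}
where $f_k$ is a Schwartz function with Fourier transform supported within
distance $3\delta J$ of $\rho^*(k)$. Then \eqref{conedec} holds in
$L^6(\bbR\times\bbT^2)$, with $f_I$ the part of the sum where $k_1/k_2\in I$.
To see this multiply $f$ by $\varphi(z/L)$, where $\widehat\varphi$ is smooth and
supported in the disc of radius $1/4$ about $(1,0)$. This increases every slope
slightly, so for large $L$ each term stays in its own sector. Now rescale by $J$,
apply \eqref{conedec}, and let $L\to\infty$.

\section{A sixth power estimate}\label{sec:six}

\begin{prop}\label{prop:six}
Let $\Om$ be an arbitrary convex domain, $J\le R$ and $h\in\cH_J$. Then
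\begin{equation}\label{six}
\Big(\frac1R\int_{R/2}^{3R}\sup_z|F_{J,h}(t,z)|^6dt\Big)^{1/6}
\lc R^\eps\cA^{1/2}\om_J\big((hJ)^{1/3}+h^{1/2}J^{-1/6}\big).
\end{equation}
If $\partial\Om$ is of class $C^{1,\alpha}$ then $R^\eps$ may be replaced by $J^\eps$.
\end{prop}

We begin by showing that caps are short in those directions where $\ga$ is flat.

\begin{lem}\label{lem:cap}
Let $|s|\le1$, $\theta=(s,1)/|(s,1)|$ and $0<r\le2$. Then
\[
\mu(\theta,\delta)\lc r^{-1}\big(\delta+\ga(s+r)-2\ga(s)+\ga(s-r)\big).
\]
\end{lem}

\pf{Proof}
A point $x$ of the cap satisfies $\ga(s)-2\delta\le sx_1+x_2\le\ga(s)$. Hence
$\ga(s\pm r)\ge\ga(s)\pm rx_1-2\delta$. For two points $x,x'$ of the cap this gives
\[
r|x_1-x_1'|\le4\delta+\ga(s+r)-2\ga(s)+\ga(s-r).
\]
Also $|x_2-x_2'|\le|x_1-x_1'|+2\delta$.\qed

\pf{Proof of Proposition \ref{prop:six}}
After splitting $\bbD_J$ into four parts and rotating by multiples of $\pi/2$ we
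may assume that $|k_1|\le k_2$ for all $k$ in the sum. Write $a_k=a_{k,h}$. Choose a
Schwartz function $w$ with $|w|\ge1$ on $[1/2,3]$ and with $\widehat w$ supported in
$[-1,1]$, and put
\begin{equation}\label{deffk}
f_k(t)=w(t/R)\,\widehat\zeta(\eta k)\,b_{k,h}(t).
\end{equation}
By Lemma \ref{lem:dec}, $\widehat{f_k}$ is supported within distance $3/h$ of
$\rho^*(k)$, and $|f_k(t)|\lc\om_Ja_k(1+|t|/R)^{-2}$.

Let $f$ be as in \eqref{periodic}, and let $f_\bbS$ be the part of the sum with
$k\in\bbS$. Let $\|\cdot\|$ be the $L^6$ norm on $\bbR\times\bbT^2$ for the measure
$R^{-1}dt\,dz$. We estimate four of the six factors trivially and use Parseval's
identity in $z$ for the other two. This gives
\begin{equation}\label{local}
\om_J^{-2}\|f_\bbS\|^2\lc\Big(\sum_{k\in\bbS}a_k\Big)^{4/3}\Big(\sum_{k\in\bbS}a_k^2\Big)^{1/3}
\le(\card\bbS)^{2/3}\sum_{k\in\bbS}a_k^2.
\end{equation}

Apply Proposition \ref{prop:cone} with $\delta=1/(hJ)$. For each $I$ we sort the $k$
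with $k_1/k_2\in I$ into $O(\log 2J)$ classes, according to the nearer endpoint of
$I$ and to the distance of $k_1/k_2$ from it. In a given class this distance is either
less than $(2J)^{-2}$, or it lies in $[r,2r)$ for a fixed dyadic $r\ge(2J)^{-2}$.
The total number of classes is $M\lc\delta^{-1/2-\eps}\log2J$, and
\begin{equation}\label{classes}
\|f\|^2\lc\delta^{-\eps}\log(2J)\sum_\bbS\|f_\bbS\|^2.
\end{equation}

Suppose first that the class $\bbS$ lies on one ray from the origin. This is always
so for classes of the first kind, since distinct slopes differ by more than
$(2J)^{-2}$. Then $\card\bbS\le2g(k)$ for each $k\in\bbS$. By \eqref{local} and
\eqref{defA} all such classes together contribute $O(\om_J^2\cA h/J)$ to the sum in
\eqref{classes}.

Now suppose that $\bbS$ meets at least two rays. The convex hull of $\bbS\cup\{0\}$
is then a nondegenerate lattice polygon, and it lies in a triangle of area $2J^2r$.
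By Pick's theorem
\begin{equation}\label{pick}
\card\bbS\lc J^2r.
\end{equation}
If $k\in\bbS$ and $s=k_1/k_2$ then $s\pm r$ belong to the closure of $I$, which is
$O(\delta)$-flat. So the second difference in Lemma \ref{lem:cap} is $O(\delta)$, and
\begin{equation}\label{shortcap}
\mu(\kunit,\delta)\lc\delta/r.
\end{equation}
This says that $a_k\lc(J^2r)^{-1}$. Therefore $\sum_{k\in\bbS}a_k\lc1$, however
wide the sector is. By \eqref{local} and H\"older's inequality these classes
contribute at most a constant times
\[
\om_J^2\sum_\bbS\Big(\sum_{k\in\bbS}a_k^2\Big)^{1/3}
\le\om_J^2M^{2/3}(\cA h/J)^{1/3}
\lc\om_J^2\,\delta^{-\eps}\log(2J)\,\cA^{1/3}h^{2/3}.
\]
Altogether
\begin{equation}\label{sixtorus}
\|f\|\lc(J/\delta)^{\eps}\cA^{1/2}\om_J\big(h^{1/3}+h^{1/2}J^{-1/2}\big).
\end{equation}
For fixed $t$ the function $f(t,\cdot)$ is a trigonometric polynomial of degree
$O(J)$, so that $\sup_z|f(t,z)|^6\lc J^2\int_{\bbT^2}|f(t,z)|^6dz$. Since
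$J/\delta\le R^3$ this proves \eqref{six}.

Finally let $\partial\Om\in C^{1,\alpha}$, so that
$\mu(\theta,\delta)\gc\delta^{1/(1+\alpha)}$ for $\delta\le1$.
Put $B=2(1+\alpha)/\alpha$. If $hJ\le J^B$ the loss in \eqref{sixtorus} is already
$J^{O(\eps)}$. If $hJ>J^B$ we decouple only down to $\delta=J^{-B}$. The classes on one
ray are treated as before. For the other classes \eqref{shortcap} forces
$r\lc\delta^{\alpha/(1+\alpha)}=J^{-2}$, and so $\card\bbS\lc1$ by \eqref{pick}.
By \eqref{local} they too contribute $O(\om_J^2\cA h/J)$.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rot}}\label{sec:proofs}

Both theorems follow from an inequality which holds for all convex domains.

\begin{prop}\label{prop:tail}
For every convex domain and every $V>0$
\[
\meas\{t\in[R,2R]:E^*(t)>V\}\lc\cA^4R^{5+\eps}V^{-8}.
\]
Moreover $E^*(t)\lc\cA^{1/2}R^{2/3}$ for $R\le t\le2R$.
\end{prop}

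\pf{Proof}
The pointwise bound follows from \eqref{sandwich}, \eqref{pieces} and
\eqref{trivial} with $\eta=R^{-1/3}$.

For the first assertion we may assume $R^{1/2}\le V\lc R$, since always
$E^*(t)\lc R$. Take $\eta=cV/R$, with $c$ so small that $\eta\le1$ and the term $CR\eta$ in
\eqref{sandwich} is at most $V/2$. If $E^*(t)>V$ then by \eqref{pieces} there are
$J$, $h$ and a sign such that
\[
\sup_z|F_{J,h}(t\pm\eta,z)|>W,\qquad\text{ where } W\approx V/\log^2R.
\]
By \eqref{trivial} this is possible only if $J\gc W^2/(\cA R)$.
On the other hand $\om_JJ\le1/\eta\lc R/V$. For each such pair $(J,h)$,
Proposition \ref{prop:six} bounds the measure of the set of these $t$ by a constant times
\[
R^{1+\eps}\cA^3W^{-6}\om_J^6\big(R^2J^2+R^3J^{-1}\big)
\lc R^{1+\eps}\cA^3W^{-6}\big(R^4V^{-2}+\cA R^4W^{-2}\big).
\]
It remains to sum over the $O(\log^2R)$ pairs.\qed

\pf{Proof of Theorem \ref{thm:main}}
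Here $\cA\lc1$, so \eqref{tail} is contained in Proposition \ref{prop:tail}.
Integrating it against $V^7dV$ over $R^{1/2}\le V\lc R^{2/3}$ gives
$\cG_8^*(R)\lc R^{1/2+\eps}$. For $p<8$ we use H\"older's inequality, and for $p>8$
the bound $E^*(t)\lc R^{2/3}$.\qed

\pf{Proof of Theorem \ref{thm:rot}}
We first recall why caps are short on average, {\it cf.} \cite{BCI}. Let
$\mathcal M$ be the Hardy--Littlewood maximal function of the measure $\ga''$, whose
mass is at most $2r_2$. Lemma \ref{lem:cap} gives
$\mu(\theta,\delta)\lc\delta/r+r\mathcal M(s)$. For $\delta\le1$ we choose
$r^2=\delta/(1+\mathcal M(s))$ and find that
$\mu(\theta,\delta)^2\lc\min\{1,\delta(1+\mathcal M(s))\}$. By the weak type $(1,1)$
inequality, applied in each of four quarter circles,
\[
\int_{S^1}\mu(\theta,\delta)^2d\theta\lc\delta\log(2/\delta).
\]
Let $\Om_\vartheta$ be the domain rotated through the angle $\vartheta$. Replace the
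maxima in \eqref{defA} by sums and use \eqref{gcd}. This yields
$\int_0^{2\pi}\cA_{\Om_\vartheta}(R)\,d\vartheta\lc\log^3R$. Hence
$\sum_jj^{-5}\cA_{\Om_\vartheta}(2^j)<\infty$ for almost every $\vartheta$.
For such $\vartheta$ the previous proof gives \eqref{tail} and \eqref{moments} when
$R$ is a power of $2$, and so for all $R$.\qed

\medskip

The upper bound in Theorem \ref{thm:ae} is now immediate. For every $a_0>0$ we have
$\int_{a_0}^{2a_0}E^*(ma)^8da=O(m^{4+\eps})$. Therefore
$\sum_mm^{-5-2\eps}E^*(ma)^8$ converges for almost every $a$.

\section{Proof of Theorem \ref{thm:noloss}}\label{sec:noloss}

For the high frequencies we need a power saving in mean square. As in \cite{ISS2}
this leads to a weighted count of lattice points in thin annuli for $\rho^*$.
Since we average over a long interval, the following simple lemma suffices.

\begin{lem}\label{lem:annulus}
Let $h\in\cH_J$, $h\ge1$, $\lambda>0$, and
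$\bbA=\{k\in\bbD_J:|\rho^*(k)-\lambda|\le6/h\}$.
Then $a_{k,h}\lc1/J$ for all but $O(J^{2/3})$ of the points $k\in\bbA$.
\end{lem}

\pf{Proof}
The convex hull of $\bbA$ is a lattice polygon of perimeter $O(J)$. It therefore has
$O(J^{2/3})$ vertices (\cite{J}, or \cite[\S7]{ISS2}). Let $k\in\bbA$ be a point which
is not a vertex. Put $\theta=k/|k|$, and choose $x,x'$ in the cap of height $1/(hJ)$
with $|x-x'|=\mu(\theta,1/(hJ))$.

There is $l\in\bbA$, $l\ne k$, with $\inn{l-k}{x+x'}\ge0$. On the other hand
\[
\inn{l-k}x\le\rho^*(l)-\rho^*(k)+3/h\le15/h,
\]
and the same holds for $x'$. So both inner products are at most $15/h$ in absolute
value. As $|l-k|\ge1$, the points $x$ and $x'$ lie within $15/h$ of a line through the
origin, and thus $|\det(x,x'-x)|\lc1/h$. But $\inn x\theta\ge r_1/2$ and
$|\inn{x'-x}\theta|\le1/h$, so this determinant is at least $r_1|x-x'|/2-O(1/h)$ in
absolute value. Hence $|x-x'|\lc1/h$, which is the assertion.\qed

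\medskip

Fix $z$, take $\eta=R^{-3/5}$, and let $\|\cdot\|_p$ now denote the $L^p$ norm on
$[R/2,3R]$ for the measure $dt/R$. We claim that
\begin{equation}\label{Ltwo}
\|F_{J,h}(\cdot,z)\|_2^2\lc R^{8/9}\qquad\text{ if }\ R^{1/3}<J\le R.
\end{equation}
For $h\le1$ this follows from \eqref{trivial}, so let $h\ge1$. The functions $f_k$ and
$f_l$ in \eqref{deffk} are orthogonal unless $|\rho^*(k)-\rho^*(l)|\le6/h$. The set
$\bbA$ in Lemma \ref{lem:annulus} has $O(J)$ points, and $a_{k,h}\lc h^{1/2}J^{-3/2}$.
Therefore
\begin{align*}
\|F_{J,h}(\cdot,z)\|_2^2&\lc\om_J^2\sum_{|\rho^*(k)-\rho^*(l)|\le6/h}a_{k,h}a_{l,h}\\
&\lc\om_J^2(hJ)^{1/2}\big(h^{1/2}J^{-5/6}+1\big)\lc RJ^{-1/3}+(R/\eta)^{1/2},
\end{align*}
and \eqref{Ltwo} follows.

Put $S_J=2\operatorname{Re}\sum_hF_{J,h}(\cdot,z)$. For $J\le R^{1/3}$ the last part of
Proposition \ref{prop:six} gives $\|S_J\|_6\lc R^{1/2}J^{-1/6+\eps}$, and
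\eqref{trivial} gives $\|S_J\|_\infty\lc(RJ)^{1/2}$. Hence
\begin{equation}\label{low}
\|S_J\|_p\lc R^{1/2}J^{\frac12-\frac4p+\eps},\qquad p\ge6,\quad J\le R^{1/3}.
\end{equation}
Let $Y=E_\eta(\cdot,z)-\sum_{J\le R^{1/3}}S_J$. By \eqref{pieces} and \eqref{Ltwo} we have
$\|Y\|_2\lc R^{4/9}\log^2R$. Since $|E_\eta|\le E^*$, Theorem \ref{thm:main} and
\eqref{low} give $\|Y\|_8\lc R^{1/2+\eps}$. Now fix $p$ with $6\le p<8$. Interpolating these
two bounds for $Y$ and summing \eqref{low}, we find $c=c(p)>0$ such that
\begin{equation}\label{approx}
\Big\|E_\eta(\cdot,z)-\sum_{J<K}S_J\Big\|_p\lc R^{1/2}(K^{-c}+R^{-c}),
\qquad 1\le K\le R^{1/3}.
\end{equation}
The case $K=1$, together with \eqref{sandwich}, proves \eqref{noloss}.

For the second part we need the classical asymptotic formula for $c_k$. We include the
proof because only two derivatives are available. Note that a $C^2$ boundary which
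satisfies \eqref{curv} has positive curvature.

\begin{lem}\label{lem:asymp}
Let $\partial\Om$ be $C^2$ with positive curvature, and let $\varrho(k)$ be the radius of
curvature at the point with outer normal $k/|k|$. Then, as $t\to\infty$ and uniformly in
$k\ne0$,
\[
c_k(t)=\frac{t^{1/2}}{2\pi|k|^{3/2}}\Big(\sqrt{\varrho(k)}\,e\big(t\rho^*(k)-\tfrac38\big)
+\sqrt{\varrho(-k)}\,e\big(\tfrac38-t\rho^*(-k)\big)+o(1)\Big).
\]
\end{lem}

\pf{Proof}
Use Lemma \ref{lem:dec} with $R=t$, and fix a large power of two, $M$. The terms with
$h<t/M$ contribute $O(M^{-1/2}t^{1/2}|k|^{-3/2})$, and $d_k$ is negligible. The sum of the
remaining $b_{k,h}$ is
\[
t|k|^{-1}e(t\rho^*(k))\int_0^\infty\beta(v/M)L_k(v/t)e(-v)\,dv.
\]
By Taylor's formula $L_k(s)=(1+o(1))(8\varrho(k)s/|k|)^{1/2}$ as $s\to0$, uniformly in $k$.
Also $\int_0^\infty\beta(v/M)v^{1/2}e(-v)dv\to\Gamma(3/2)(2\pi)^{-3/2}e(-3/8)$ as $M\to\infty$.
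We let first $t$ and then $M$ tend to infinity. The terms $\overline{b_{-k,h}}$ give the second
summand.\qed

\medskip

By this lemma, for fixed $K$ we have $\sum_{J<K}S_J(t)=t^{1/2}(T_K(t)+o(1))$. Here $T_K$ is a
finite sum of exponentials with real frequencies, independent of $R$. Since $T_K$ is
uniformly continuous and $R\eta=o(R^{1/2})$, \eqref{sandwich} and \eqref{approx} give
\[
\limsup_{R\to\infty}\Big(\frac1R\int_R^{2R}|t^{-1/2}E(t,z)-T_K(t)|^pdt\Big)^{1/p}\lc K^{-c}.
\]
Summing over dyadic intervals we obtain the asserted almost periodicity. The moments of
$T_K$ exist, and H\"older's inequality with $p=7$ transfers this to $t^{-1/2}E(t,z)$.\qed

\section{On the sharpness of the exponents}\label{sec:sharp}

We use a periodic variant of Jarn\'\i k's idea \cite{J}. The disc is perturbed so that,
for all $t$ in an arithmetic progression, the supporting lines of $t\Om$ in many rational
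directions pass very close to lattice points.

\medskip

\noindent{\bf The domain.}
Let $N_1$ be large, and put $N_{n+1}=2^{N_n}$ and $P_n=N_n^3\log N_n$. We define smooth
functions $q_n$ on $S^1$, starting with $q_0=1$.

Suppose that $q_{n-1}$ is given, and write $N=N_n$, $P=P_n$. The angle between two distinct
primitive vectors $k,k'\in\bbZ^2$ is at least $1/(|k||k'|)$. Hence, for primitive $k$ with
$|k|\le N$, the open arcs of radius $1/(2|k|N)$ about $k/|k|$ are disjoint. On each of these
arcs we add to $q_{n-1}$ a rescaled standard bump function, of height at most $1/(P|k|)$,
chosen so that the resulting function $q_n$ satisfies
\begin{equation}\label{rational}
P|k|\,q_n(k/|k|)\in\bbZ.
\end{equation}
Then \eqref{rational} holds for all $k$ with $0<|k|\le N$, primitive or not. Moreover
\[
\|q_n-q_{n-1}\|_\infty\le1/P,\qquad\|q_n-q_{n-1}\|_{C^2}\lc N^3/P=1/\log N.
\]
If $N_1$ is large enough, $q_n$ converges in $C^2$ to a function $q$ with
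$\|q-1\|_{C^2}\le1/10$. This is the support function of a convex domain $\Om$ with $C^2$
boundary and radius of curvature $q+q''\in[1/2,2]$.

Since $\|q-q_n\|_\infty\le2/P_{n+1}$ we have, for any fixed $A$ and as $n\to\infty$,
\begin{equation}\label{aligned}
e(t\rho^*(k))=1+o(1)\qquad\text{ if }\ 0<|k|\le N,\quad t\in P\bbZ,\quad|t|\le N^A.
\end{equation}

\pf{Proof of Theorem \ref{thm:sharp}}
Let $\Psi\ge0$ be smooth, supported in $(1/8,1/2)$ and equal to $1$ on $[1/4,1/3]$. Define
$\psi$ by $\int\psi(s)e(\lambda s)ds=\Psi(\lambda)$, and put $\psi_N(s)=N\psi(Ns)$.
Let $R$ satisfy $N\approx R^{2\sigma-1}$; the precise choice is made below. Then $P=o(R)$,
because $\sigma<2/3$.

Take $\eta=R^{-2}$ and $t\in P\bbZ\cap[R+1,2R-1]$. We regard \eqref{poisson} as defined for
all real arguments, and integrate $E_\eta(t+s,0)$ against $\psi_N(s)\,ds$. Since $N$ is a power
of $R$, the range $|s|>1$ is negligible.

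If $|k|>2N$, the spectra of $b_{k,h}$ and $\overline{b_{-k,h}}$ do not meet $[0,N/2]$. So only
the terms $d_k$ contribute, and their total is $O(\log R)$. For $|k|\le2N$ we use Lemma
\ref{lem:asymp} and \eqref{aligned}. We obtain
\[
\Big|\int_{-1}^1E_\eta(t+s,0)\psi_N(s)\,ds\Big|
=\frac{t^{1/2}}{2\pi}\sum_{k\ne0}\frac{\sqrt{\varrho(k)}}{|k|^{3/2}}
\Psi\Big(\frac{\rho^*(k)}N\Big)+o\big((RN)^{1/2}\big).
\]

Let $\cN(t)=\card(\bbZ^2\cap t\Om)$. Then
$|E(t,0)-E_\eta(t,0)|\le\cN(t+\eta)-\cN(t-\eta)$, and the integral of the right hand side over
an interval of length $2$ in $[R,2R]$ is $O(\eta R)$. So we may replace $E_\eta$ by $E$. Hence
there is an absolute constant $c_1>0$ such that, for large $n$,
\[
\int_{-1}^1|E(t+s,0)|\,|\psi_N(s)|\,ds\ge2c_1\|\psi\|_1(RN)^{1/2}.
\]

We now fix $R$ by $V:=R^\sigma=c_1(RN)^{1/2}$, and let $X=\{t\in[R,2R]:|E(t,0)|>V\}$.
The last inequality shows that the integral of $|E|$ over $X\cap[t-1,t+1]$ is $\gc V/N$.
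Summing over the $\approx R/P$ values of $t$ gives
\[
\int_X|E(t,0)|\,dt\gc\frac{VR}{PN}\approx\frac{R^5V^{-7}}{\log R}.
\]
By \eqref{tail}, the part of this integral where $|E|>VR^\eps$ is $O(R^{5-6\eps}V^{-7})$, and
may be discarded. Therefore $\meas(X)\gc R^{5-\eps}V^{-8}/\log R$, which implies
\eqref{taillower}.

It follows that $\cG_p(R,0)^p\ge R^{4+(p-8)\sigma-\eps}$ for these $R$. The last assertion of
the theorem is obtained by letting $\sigma\to2/3$.\qed

\pf{Completion of the proof of Theorem \ref{thm:ae}}
Let $\Phi\ge0$ be smooth, supported in the unit disc and equal to $1$ for $|\xi|\le1/2$.
The kernel $\sum_k\Phi(k/N)e(\inn kz)$ is bounded in $L^1(\bbT^2)$, uniformly in $N$. Hence
$E^*(t)\gc|\sum_{k\ne0}\Phi(k/N)c_k(t)|$.

Suppose that $P/2\le t\le N^5$ and $\dist(t,P\bbZ)\le1/(100N)$. By \eqref{aligned}, for
$0<|k|\le N$ both exponentials in Lemma \ref{lem:asymp} have real part less than $-1/2$.
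Therefore, for large $n$,
\begin{equation}\label{spike}
E^*(t)\gc(tN)^{1/2}.
\end{equation}

Let $a$ range over a compact subinterval of $(0,\infty)$, and put $Q=\lceil100NP\rceil$.
By Dirichlet's theorem there is a positive integer $m\le Q$ with $\dist(ma/P,\bbZ)\le1/Q$.
For large $n$ the nearest integer is not $0$, so $ma\ge P/2$. For a given $m\gc P$ the set of
$a$ satisfying this inequality has measure $O(1/Q)$. Thus the set of $a$ admitting a solution
$m\le Q/\log N$ has measure $O(1/\log N)$, and this is summable in $n$.

By the Borel--Cantelli lemma, for almost every $a$ and all large $n$ we have
$N^4\lc m\lc N^4\log N$. Now \eqref{spike} gives $E^*(ma)\gc m^{5/8}(\log m)^{-1/8}$.\qed

\begin{thebibliography}{99}

\bibitem{B} P. Bleher,
{\it On the distribution of the number of lattice points inside a family of convex ovals},
Duke Math. J. 67 (1992), 461--481.

\bibitem{BD} J. Bourgain and C. Demeter,
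{\it The proof of the $l^2$ decoupling conjecture},
Ann. of Math. 182 (2015), 351--389.

\bibitem{BW} J. Bourgain and N. Watt,
{\it Decoupling for perturbed cones and the mean square of $|\zeta(\frac12+it)|$},
Int. Math. Res. Not. (2018), 5219--5296.

\bibitem{BCI} L. Brandolini, L. Colzani, A. Iosevich, A. Podkorytov and G. Travaglini,
{\it Geometry of the Gauss map and lattice points in convex domains},
Mathematika 48 (2001), 107--117.

\bibitem{CGG} L. Colzani, B. Gariboldi and G. Gigante,
{\it $L^p$ norms of the lattice point discrepancy},
arXiv:1805.06520.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang,
{\it Improved decoupling for the parabola},
J. Eur. Math. Soc. 26 (2024), 875--917.

\bibitem{HB} D. R. Heath-Brown,
{\it The distribution and moments of the error term in the Dirichlet divisor problem},
Acta Arith. 60 (1992), 389--415.

\bibitem{Hu1} M. N. Huxley,
{\it The mean lattice point discrepancy},
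Proc. Edinburgh Math. Soc. 38 (1995), 523--531.

\bibitem{Hu2} M. N. Huxley,
{\it Exponential sums and lattice points III},
Proc. London Math. Soc. 87 (2003), 591--609.

\bibitem{Hu3} M. N. Huxley,
{\it A fourth power discrepancy mean},
Monatsh. Math. 173 (2014), 231--238.

\bibitem{ISS1} A. Iosevich, E. Sawyer and A. Seeger,
{\it Mean square discrepancy bounds for the number of lattice points in large convex bodies},
J. Anal. Math. 87 (2002), 209--230.

\bibitem{ISS2} A. Iosevich, E. Sawyer and A. Seeger,
{\it Mean lattice point discrepancy bounds, II: Convex domains in the plane},
J. Anal. Math. 101 (2007), 25--63.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak,
{\it Lattice points in large regions and related arithmetic functions: recent developments in a
very classic topic}, arXiv:math/0410522.

\bibitem{J} V. Jarn\'\i k,
{\it \"Uber die Gitterpunkte auf konvexen Kurven},
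Math. Z. 24 (1926), 500--518.

\bibitem{K} D. G. Kendall,
{\it On the number of lattice points inside a random oval},
Quart. J. Math. Oxford 19 (1948), 1--26.

\bibitem{No} W. G. Nowak,
{\it On the average order of the lattice rest of a convex planar domain},
Math. Proc. Cambridge Philos. Soc. 98 (1985), 1--4.

\bibitem{PS} M. Pramanik and A. Seeger,
{\it $L^p$ regularity of averages over curves and bounds for associated maximal operators},
Amer. J. Math. 129 (2007), 61--103.

\bibitem{Ro} H. Roy,
{\it Uniform decoupling for convex curves},
arXiv:2505.02981.

\bibitem{SZ} A. Seeger and S. Ziesler,
{\it Riesz means associated with convex domains in the plane},
Math. Z. 236 (2001), 643--676.

\end{thebibliography}

\end{document}
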